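\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{hyp}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title{Optimal transport maps on sub-Riemannian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, the Monge problem is solved on every Carnot group, and more generally on every sub-Riemannian Lie group, for compactly supported densities of bounded variation. When the cost is a power $p>1$ of the distance, the optimal plan is shown to be unique, to be induced by a map, and to move mass along normal geodesics only. Nothing is assumed about the step, the abnormal geodesics or the regularity of the distance. To our knowledge, existence of an optimal map in this generality was open even for smooth densities. The proof treats Kantorovich potentials as subgradients and estimates the Bregman divergence between a transport problem and its translates. For densities with two integrable derivatives, the same estimate yields the absolute continuity of displacement interpolants and an optimal map for the distance cost. Uniqueness and absolute continuity of Wasserstein barycenters are finally deduced.
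\end{abstract}

\section{Introduction}

Let $\G$ be a connected Lie group with a left-invariant sub-Riemannian distance $d$ (see \cite{ABB20} for background). The main examples are Carnot groups, which are the tangent spaces of sub-Riemannian manifolds at regular points. Given compactly supported probability measures $\mu,\nu$ on $\G$ and $1\le p<\infty$, the Monge problem consists in minimizing
\begin{equation}\label{eq:monge}
T\longmapsto\int d^p(x,T(x))\,d\mu(x)\quad\text{over Borel maps such that } T_\#\mu=\nu .
\end{equation}
For $p=2$ and an absolutely continuous (a.c.) measure $\mu$, this problem has a unique solution in Euclidean spaces \cite{Bre91} and on Riemannian manifolds \cite{McC01}. Ambrosio and Rigot \cite{AR04} obtained the same conclusion on the Heisenberg group. Whether optimal maps exist on all Carnot groups has remained open since then; see \cite{FR10,Rif14,Bad19} for the sub-Riemannian Monge problem.

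The difficulty comes from abnormal geodesics. The usual proof differentiates a Kantorovich potential in all directions and uses the resulting covector to identify the trajectory of the mass. Near the end points of abnormal geodesics, however, $d^2$ may be only H\"older continuous in coordinates, and the potentials are not known to be differentiable almost everywhere.

Our first result is that \eqref{eq:monge} has a unique solution on every such group, for every $p>1$, when $\mu$ and $\nu$ have densities of bounded variation. Fractional smoothness of order greater than $1-1/s$ is enough, where $s$ is the step. Almost every particle follows a normal geodesic, even when the group has geodesics that are not normal.

Our second result concerns densities with two integrable derivatives. We prove that their displacement interpolants are a.c., and that \eqref{eq:monge} also has a solution for $p=1$. Both results have counterparts for Wasserstein barycenters.

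Our proof shares an ingredient with the stability argument of Bigot, Cazelles and Papadakis for penalized barycenters \cite{BCP19}. They use Kantorovich potentials as subgradients of the transport cost and add the subgradient inequalities of two problems. This bounds a symmetric Bregman divergence by the difference of the potentials, integrated against the difference of the data. We also use the potentials as subgradients, but consider the divergence of the transport cost itself and take as second problem a left translate of the first. For a translation of size $\eps$, the potentials change by $o(1)$ and densities of bounded variation change by $O(\eps)$. The divergence is therefore $o(\eps)$, and we show that this can replace the differentiability of the potentials.

We stress that both marginals are required to have some smoothness. The case of a merely a.c.\ source and an arbitrary target is not settled here (see Section~\ref{sec:scope}).

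\subsection{Related work in the literature}

\paragraph*{Optimal maps from the regularity of the distance.}
Agrachev and Lee \cite{AL09} solved the quadratic problem when $d^2$ is locally Lipschitz in coordinates, which covers step two. Figalli and Rifford \cite{FR10} showed that this regularity is only needed off the diagonal. Badreddine \cite{Bad19} went beyond the Lipschitz case for structures of rank two in dimension four, using the special form of their abnormal curves. These are the closest earlier results. They allow more general measures than ours, but they restrict the geometry.

\paragraph*{Optimal maps from measure contraction.}
On metric measure spaces, optimal maps can be obtained by combining a non-branching condition with a lower bound on the contraction of volume along geodesics \cite{CH15,CM17,Kel17}. Such hypotheses are not available on general Carnot groups. In particular, the measure contraction property already fails on the Engel group \cite{BR25}.

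\paragraph*{Interpolation, distance cost and barycenters.}
Displacement interpolants are known to be a.c.\ on the Heisenberg group \cite{FJ08}, and when $d^2$ is locally semiconcave off the diagonal \cite{FR10}. The case $p=1$ was solved on the Heisenberg group in \cite{DPR11}, and under non-branching and volume conditions in \cite{BC13}. Wasserstein barycenters were introduced in \cite{AC11} and studied on Riemannian manifolds in \cite{KP17}. The associated multi-marginal problem on the Heisenberg group is the subject of \cite{PPV21}.

\paragraph*{Comparison with translates.}
Comparing a solution of a convex problem with its translates is the principle of regularity by duality \cite{San18}. Our estimate is also related to the five gradients inequality of \cite{DMSV16}, which was extended to Lie groups in \cite{DMR24}. The link between subgradients of the distance and normal geodesics appears in \cite{RT05}. Our entropy estimate is a commutator argument in the spirit of \cite{DL89}. For $p=1$ we use the secondary variational problem of \cite{AP03}, together with an overlap argument of the kind found in \cite{Gig12,BC13}.

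\subsection{Contributions and structure of the paper}

\begin{itemize}
\item[-] Section~\ref{sec:def} fixes the notation and states the Bregman estimate used throughout.
\item[-] Section~\ref{sec:maps} gives the existence, uniqueness and normality of the optimal transport for $p>1$. The main result is Theorem~\ref{th:main}.
\item[-] Section~\ref{sec:ac} treats displacement interpolants, the distance cost and barycenters.
\item[-] Section~\ref{sec:discuss} illustrates the results and lists what remains open.
\item[-] Appendix~\ref{app} contains the proofs.
\end{itemize}

\section{Definitions, notation and first results}\label{sec:def}

\subsection{Sub-Riemannian Lie groups and their geodesics}

Let $\G$ be a connected Lie group of dimension $n$, with identity $e$ and Lie algebra $\g$. We fix a scalar product on $\g$ and a subspace $V$ that generates $\g$ as a Lie algebra. The step $s$ is the smallest integer such that the brackets of length at most $s$ of elements of $V$ span $\g$. An orthonormal basis $X_1,\dots,X_r$ of $V$ is identified with left-invariant vector fields, and $\nabla_Hf=\sum_i(X_if)X_i$.

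Densities are taken with respect to a \emph{right} Haar measure, written $dx$ or $dh$. Thus $\int X_if\,dx=0$ for $f\in C^1_c(\G)$. For $h=\exp Z$ close to $e$, we write $|h|=|Z|$, and we set $B_\eps=\{h:|h|<\eps\}$. The set $B_\eps$ is an ordinary coordinate ball, with volume of order $\eps^n$.

\begin{defi}
An absolutely continuous curve $\gamma:[0,1]\to\G$ is \emph{horizontal} if its left-trivialized velocity $u=\gamma^{-1}\dot\gamma$, called its \emph{control}, belongs to $L^2([0,1],V)$. The distance $d(x,y)$ is the infimum of the $L^2$ norm $\|u\|$ over horizontal curves from $x$ to $y$. A curve attaining the infimum is a \emph{geodesic}.
\end{defi}

We use the following classical facts \cite{ABB20}. The distance $d$ is finite and left-invariant, it induces the topology of $\G$, and its closed balls are compact. Any two points $x,y$ are joined by a geodesic, and its control satisfies $|u(t)|=d(x,y)$ for a.e.\ $t$. By the ball-box theorem, for every compact set $K$ and all small $h$,
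\begin{equation}\label{eq:ballbox}
d(x,hx)=d(e,x^{-1}hx)\le C_K|h|^{1/s},\qquad x\in K.
\end{equation}

\begin{defi}
A geodesic $\gamma$ with control $u$ is \emph{normal} if there is $\lambda\in\g^*$ such that
\begin{equation}\label{eq:normal}
u(t)=\sum_{i=1}^r\lambda(\Ad_{\gamma(t)}X_i)\,X_i\quad\text{for a.e. }t.
\end{equation}
It is \emph{abnormal} if the right-hand side vanishes identically for some $\lambda\ne0$.
\end{defi}

Equation \eqref{eq:normal} is the Hamiltonian geodesic equation, with $\lambda$ the conserved right-trivialized covector. It is an ordinary differential equation for $\gamma$ with smooth coefficients. A normal geodesic is therefore smooth, and determined by $\gamma(0)$ and $\lambda$. Some Carnot groups have geodesics that are not normal \cite{GK95}.

\subsection{Kantorovich potentials and assumptions on the marginals}

Let $\mu,\nu$ be compactly supported probability measures. We denote by $W_p^p(\mu,\nu)$ the minimum of $\int d^p(x,y)\,d\pi$ over the couplings $\pi$ of $\mu$ and $\nu$. A minimizer is an \emph{optimal plan}. If an optimal plan has the form $(\mathrm{id},T)_\#\mu$, then $T$ solves \eqref{eq:monge}.

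\begin{thm}[Kantorovich duality, see {\cite[Theorem 5.10]{Vil09}}]\label{th:duality}
Let $K$ be a compact set whose interior contains the supports of $\mu$ and $\nu$. There exist functions $\phi,\psi:K\to\R$, Lipschitz for $d$, such that
\begin{equation}\label{eq:dual}
\phi(x)+\psi(y)\le d^p(x,y)\ \text{ on }K\times K,\qquad
\int\phi\,d\mu+\int\psi\,d\nu=W_p^p(\mu,\nu).
\end{equation}
\end{thm}

We call $(\phi,\psi)$ an \emph{optimal pair}. For $h\in\G$, we write $h\mu$ for the image of $\mu$ under $x\mapsto hx$, and $\phi^h(x)=\phi(hx)$. Two levels of smoothness will be considered for a compactly supported probability measure $\mu$.

\begin{hyp}\label{hyp:1}
One has $\|h\mu-\mu\|_{TV}=o(|h|^{1-1/s})$ as $h\to e$.
\end{hyp}

\begin{hyp}\label{hyp:2}
The measure $\mu$ has a density of class $W^{2,1}$ in local coordinates.
\end{hyp}

\begin{rmq}\label{rmq:BV}
The maps $x\mapsto\exp(tZ)x$ form the flow of a smooth vector field that depends linearly on $Z$. Integrating along this flow gives $\|h\mu-\mu\|_{TV}=O(|h|)$ whenever the density of $\mu$ has bounded variation in local coordinates. Hence Assumption~\ref{hyp:1} holds for these densities, which include the uniform densities of bounded sets of finite Euclidean perimeter. It also holds for H\"older densities of exponent greater than $1-1/s$. Assumption~\ref{hyp:2} implies Assumption~\ref{hyp:1} and, by Taylor's formula along the same flow,
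\begin{equation}\label{eq:second}
\|h\mu+h^{-1}\mu-2\mu\|_{TV}=O(|h|^2).
\end{equation}
\end{rmq}

\subsection{Bregman divergence under translations}

The functional $W_p^p$ is jointly convex for mixtures of measures, and \eqref{eq:dual} says that $(\phi,\psi)$ is a subgradient at $(\mu,\nu)$. By left invariance, $(\phi^h,\psi^h)$ is a subgradient at $(h^{-1}\mu,h^{-1}\nu)$.

\begin{defi}
For $(x,y)\in\supp\mu\times\supp\nu$ and $h$ close to $e$, set
\[
D_h(x,y)=d^p(x,y)-\phi(hx)-\psi(hy),\qquad
\DD(h)=\int(\phi-\phi^h)\,d\mu+\int(\psi-\psi^h)\,d\nu .
\]
\end{defi}

The quantity $\DD(h)$ is the Bregman divergence of $W_p^p$ between the problem and its translate. Identity \eqref{eq:bregman} below gives the symmetric divergence, in the sense used in \cite{BCP19}.

\begin{thm}[Bregman estimate]\label{th:bregman}
Let $p\ge1$ and let $(\phi,\psi)$ be an optimal pair. Then $D_h\ge0$, and $\DD(h)=\int D_h\,d\pi$ for every optimal plan $\pi$. Moreover,
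\begin{equation}\label{eq:bregman}
\DD(h)+\DD(h^{-1})=\int(\phi^h-\phi)\,d(h^{-1}\mu-\mu)+\int(\psi^h-\psi)\,d(h^{-1}\nu-\nu).
\end{equation}
If $\mu$ and $\nu$ satisfy Assumption~\ref{hyp:1}, then $\DD(h)=o(|h|)$. If they satisfy Assumption~\ref{hyp:2}, then $\DD(h)=O(|h|^2)$.
\end{thm}

The proof is in Appendix~\ref{app:bregman}.

\section{Existence, uniqueness and normality of optimal transports}\label{sec:maps}

\subsection{Geodesics between flat pairs}

We first state a pointwise form of the condition $\DD(h)=o(|h|)$.

\begin{defi}
Fix an optimal pair and a sequence $\eps_j\downarrow0$. A pair $(x,y)\in\supp\mu\times\supp\nu$ is \emph{flat} if
\[
\lim_{j\to\infty}\ \eps_j^{-n-1}\int_{B_{\eps_j}}D_h(x,y)\,dh=0 .
\]
\end{defi}

Flatness only constrains the sum $\phi(hx)+\psi(hy)$, and each term may still be rough. It is nevertheless enough to determine the trajectory.

\begin{thm}\label{th:rigid}
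Let $p\ge1$. Suppose that $(x,y_1)$ and $(x,y_2)$ are flat for the same optimal pair and the same sequence. If $p=1$, suppose also that $d(x,y_1)=d(x,y_2)$. For $i=1,2$, let $\gamma_i$ be a geodesic from $x$ to $y_i$. Then $\gamma_1=\gamma_2$, and this geodesic is normal.
\end{thm}

The proof, given in Appendix~\ref{app:maps}, shows that the two geodesics have a common Lagrange multiplier. We perturb their controls so that the two displacements of $x$ cancel at first order. The remaining displacement has size $\eps^2$. At a single point, \eqref{eq:ballbox} only bounds its effect on $\phi$ by $\eps^{2/s}$, which is too large. Flatness allows us to average the comparison over translations in $B_\eps$, and the averaged effect is $o(\eps)$.

\subsection{Existence and uniqueness}

\begin{thm}\label{th:main}
Let $\G$ be any sub-Riemannian Lie group and $1<p<\infty$. Let $\mu,\nu$ be compactly supported probability measures satisfying Assumption~\ref{hyp:1}, for instance with densities of bounded variation.
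\begin{enumerate}
\item[(i)] There is a unique optimal plan. It has the form $(\mathrm{id},T)_\#\mu$, with $T$ injective on a set of full $\mu$-measure. In particular, $T$ is the unique solution of \eqref{eq:monge} up to $\mu$-null sets.
\item[(ii)] For $\mu$-a.e.\ $x$, exactly one geodesic $\gamma_x$ joins $x$ to $T(x)$, and it is normal.
\end{enumerate}
Both conclusions hold, without Assumption~\ref{hyp:1}, whenever some optimal pair satisfies $\DD(h)=o(|h|)$.
\end{thm}

This theorem is also proved in Appendix~\ref{app:maps}.

\subsection{Discussion on the assumptions}\label{sec:scope}

Theorem~\ref{th:main} does not claim that abnormal geodesics carry no mass. It shows that those which carry mass are also normal.

Removing the assumption on $\nu$ from (ii) would settle another well-known problem. For $\nu=\delta_e$, (ii) would say that almost every point is joined to $e$ by a unique geodesic, which is normal. The end points of geodesics from $e$ that are both normal and abnormal are critical values of the sub-Riemannian exponential map, so they form a null set. The end points of all abnormal geodesics from $e$ would then form a null set. This is the minimizing Sard conjecture \cite{RT05,Rif23} for $\G$. Our argument neither uses nor proves it.

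\section{Absolute continuity and further transport problems}\label{sec:ac}

For a compactly supported probability measure $\sigma$, let $\Ent(\sigma)=\int f\log f\,dx$ if $\sigma=f\,dx$, and $\Ent(\sigma)=+\infty$ if $\sigma$ is not a.c.

\subsection{Displacement interpolation}

In the setting of Theorem~\ref{th:main}, let $\mu_t$ be the image of $\mu$ under $x\mapsto\gamma_x(t)$.

\begin{thm}\label{th:interp}
Let $1<p<\infty$. Suppose that $\mu$ and $\nu$ satisfy Assumption~\ref{hyp:2}, or more generally that $\mu$ is a.c.\ and some optimal pair satisfies $\DD(h)=O(|h|^2)$. Then $\mu_t$ is a.c.\ for every $t\in[0,1]$. If $p=2$, there is a constant $C$ such that
\[
\Ent(\mu_t)\le\Ent(\mu)+C\sqrt t,\qquad 0\le t\le1 .
\]
\end{thm}

The constant depends on the marginals, so this bound is compatible with the failure of the measure contraction property.

\subsection{The distance cost}

For $p=1$, optimal plans need not be unique, even on the real line. We select one with a second cost.

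\begin{thm}\label{th:L1}
Let $p=1$ and let $\mu,\nu$ satisfy Assumption~\ref{hyp:2}. Exactly one optimal plan minimizes $\int d^2(x,y)\,d\pi$ among all optimal plans, and it is induced by a map. In particular, \eqref{eq:monge} has a solution.
\end{thm}

Theorems~\ref{th:interp} and~\ref{th:L1} are proved in Appendix~\ref{app:ac}.

\subsection{Wasserstein barycenters}

Let $\nu_1,\dots,\nu_N$ be compactly supported probability measures, and let $\omega_1,\dots,\omega_N$ be positive weights with sum one. A barycenter is a minimizer of
\[
J(\mu)=\sum_{i=1}^N\omega_iW_2^2(\nu_i,\mu)
\]
over probability measures with finite second moment. No smoothness of a barycenter is known in advance. Its optimality takes the place of smoothness in the Bregman estimate.

\begin{thm}\label{th:bary}
If every $\nu_i$ satisfies Assumption~\ref{hyp:1}, there is a unique barycenter $\bar\mu$, and the conclusions of Theorem~\ref{th:main} hold for each pair $(\nu_i,\bar\mu)$ with $p=2$. If every $\nu_i$ satisfies Assumption~\ref{hyp:2}, then $\bar\mu$ is a.c.
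\end{thm}

The proof is in Appendix~\ref{app:bary}.

\section{Discussion}\label{sec:discuss}

As an illustration, identify a Carnot group of arbitrary rank and step with $\R^n$ through exponential coordinates. By Theorem~\ref{th:main}, the uniform measures on any two bounded Lipschitz domains are related by a unique quadratic optimal map. This includes the group of \cite{GK95}, whose non-normal geodesics then carry no mass. For compactly supported $C^2$ densities, Theorems~\ref{th:interp}--\ref{th:bary} apply as well. In particular, they apply to kernel density estimates of point clouds built with a smooth compactly supported kernel.

Two restrictions remain. The first is the smoothness of the marginals. For general a.c.\ measures, \eqref{eq:bregman} only gives $\DD(h)=o(|h|^{1/s})$, which is not enough for our argument. The second is the group structure, which lets us move a geodesic in every direction without changing its cost. Our proof does not cover general sub-Riemannian manifolds.

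\appendix

\section{Proofs of the results}\label{app}

\subsection{Proof of the Bregman estimate}\label{app:bregman}

\begin{proof}[Proof of Theorem~\ref{th:bregman}]
For small $h$, all the points considered lie in $K$. Since $d(x,y)=d(hx,hy)$, the inequality in \eqref{eq:dual} gives $D_h\ge0$. The equality in \eqref{eq:dual} gives $\int D_h\,d\pi=\DD(h)$ for every optimal plan $\pi$. In particular, $\DD\ge0$.

By a change of variables,
\begin{align}
\int(2\phi-\phi^h-\phi^{h^{-1}})\,d\mu
&=\int(\phi^h-\phi)\,d(h^{-1}\mu-\mu)\label{eq:first-form}\\
&=\int\phi\,d(2\mu-h\mu-h^{-1}\mu).\label{eq:second-form}
\end{align}
Adding \eqref{eq:first-form} to the same identity for $(\psi,\nu)$ proves \eqref{eq:bregman}.

As $\phi$ is Lipschitz for $d$, \eqref{eq:ballbox} gives $|\phi^h-\phi|\le C|h|^{1/s}$. Hence \eqref{eq:first-form} is $o(|h|)$ under Assumption~\ref{hyp:1}. Under Assumption~\ref{hyp:2}, \eqref{eq:second-form} is $O(|h|^2)$ by \eqref{eq:second}. The same bounds hold for $(\psi,\nu)$. We conclude with $0\le\DD(h)\le\DD(h)+\DD(h^{-1})$.
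\end{proof}

\subsection{Proof of existence, uniqueness and normality}\label{app:maps}

The group law is smooth in exponential coordinates. Thus there is a constant $C_0$ such that, for $h,k$ close to $e$,
\begin{equation}\label{eq:product}
\big|\,|hk|-|h|\,\big|\le C_0|k| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
If $p=1$ and $y_1=y_2=x$, both curves are constant and \eqref{eq:normal} holds with $\lambda=0$. We exclude this case from now on.

\medskip\noindent\emph{Step 1: moving the initial point of a geodesic.}
Let $\gamma$ be one of the two geodesics, with end point $y$ and control $u$. Set $m=p\|u\|^{p-2}u$ if $u\neq0$, and $m=0$ otherwise. For $w\in L^2([0,1],V)$, define
\[
A_\gamma w=\int_0^1\Ad_{\gamma(t)}w(t)\,dt\in\g .
\]
For small $\eps>0$, let $q:[0,1]\to\G$ solve
\[
q^{-1}\dot q=\eps\Ad_{\gamma(t)}w(t),\qquad q(1)=e,
\]
and put $k=q(0)$. In exponential coordinates, $q=O(\eps)$ uniformly and $\dot q=\eps\Ad_\gamma w+O(\eps^2|w(t)|)$. Therefore
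\begin{equation}\label{eq:k}
k=\exp\big(-\eps A_\gamma w+O(\eps^2)\big).
\end{equation}
The curve $t\mapsto q(t)\gamma(t)$ joins $kx$ to $y$. Its control is $\Ad_{\gamma^{-1}}(q^{-1}\dot q)+u=u+\eps w$, so that
\[
d^p(kx,y)\le\|u+\eps w\|^p=d^p(x,y)+\eps\langle m,w\rangle_{L^2}+o(\eps).
\]
When $u=0$, this expansion uses $p>1$.

For $h\in B_\eps$, left invariance and \eqref{eq:dual} give $\phi(hkx)\le d^p(kx,y)-\psi(hy)$. By the definition of $D_h$, we obtain
\begin{equation}\label{eq:move}
\phi(hkx)-\phi(hx)\le\eps\langle m,w\rangle_{L^2}+o(\eps)+D_h(x,y),
\end{equation}
where the term $o(\eps)$ does not depend on $h$.

\medskip\noindent\emph{Step 2: composing two moves.}
Let $m_1,m_2$ be associated with $\gamma_1,\gamma_2$ as in Step 1. We claim that
\begin{equation}\label{eq:claim}
A_{\gamma_1}w_1+A_{\gamma_2}w_2=0
\quad\Longrightarrow\quad
L:=\langle m_1,w_1\rangle_{L^2}+\langle m_2,w_2\rangle_{L^2}=0 .
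\end{equation}
By linearity, we may assume that $|A_{\gamma_1}w_1|<1/(2C_0)$. Take $\eps=\eps_j$ with $j$ large, set $B=B_{\eps/2}$, and let $k_1,k_2$ be the elements given by Step 1. By \eqref{eq:product} and \eqref{eq:k},
\[
Bk_1\subset B_\eps\qquad\text{and}\qquad |k_1k_2|=O(\eps^2).
\]
For $h\in B$, apply \eqref{eq:move} to $\gamma_1$ at $h$ and to $\gamma_2$ at $hk_1$. The sum of the two inequalities is
\begin{equation}\label{eq:two}
\phi(hk_1k_2x)-\phi(hx)\le\eps L+o(\eps)+D_h(x,y_1)+D_{hk_1}(x,y_2).
\end{equation}

We integrate \eqref{eq:two} over $h\in B$. Since $dh$ is right-invariant and $D_h\ge0$, the last two terms contribute at most
\[
\int_{B_\eps}\big(D_h(x,y_1)+D_h(x,y_2)\big)\,dh,
\]
which is $o(\eps^{n+1})$ by flatness. By right invariance again, the integral of the left-hand side equals
\begin{equation}\label{eq:shell}
\int\big(\mathbf 1_{Bk_1k_2}(h)-\mathbf 1_B(h)\big)\big(\phi(hx)-\phi(x)\big)\,dh .
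\end{equation}
By \eqref{eq:product}, the symmetric difference of $Bk_1k_2$ and $B$ is contained in a shell $B_{\eps/2+C\eps^2}\setminus B_{\eps/2-C\eps^2}$. This shell has volume $O(\eps^{n+1})$. On it, $\phi(hx)-\phi(x)$ tends to zero uniformly, because $\phi$ is continuous. Hence \eqref{eq:shell} is also $o(\eps^{n+1})$.

The volume of $B$ is of order $\eps^n$. Dividing by $\eps^{n+1}$ and letting $j\to\infty$, we find $L\ge0$. Replacing $(w_1,w_2)$ by its opposite proves \eqref{eq:claim}.

\medskip\noindent\emph{Step 3: the common multiplier.}
By \eqref{eq:claim}, the linear form $L$ factors through the map $(w_1,w_2)\mapsto A_{\gamma_1}w_1+A_{\gamma_2}w_2\in\g$. So there is $\lambda\in\g^*$ such that $\langle m_i,w\rangle_{L^2}=\lambda(A_{\gamma_i}w)$ for every $w$ and for $i=1,2$. Equivalently,
\begin{equation}\label{eq:mult}
m_i(t)=\sum_{a=1}^r\lambda(\Ad_{\gamma_i(t)}X_a)\,X_a\quad\text{for a.e. }t,\qquad i=1,2.
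\end{equation}

Let $\ell_i=d(x,y_i)$. The left-hand side of \eqref{eq:mult} has norm $p\ell_i^{p-1}$ for a.e.\ $t$. The right-hand side is continuous in $t$, and its value at $t=0$ does not depend on $i$. Thus $\ell_1=\ell_2$ if $p>1$. For $p=1$, this equality was assumed.

If the common length $\ell$ is zero, both curves are constant, hence equal and normal. Otherwise both solve \eqref{eq:normal} with covector $\lambda/(p\ell^{p-2})$ and initial point $x$. They are therefore normal and equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:bregman}, it suffices to assume that $\DD(h)=o(|h|)$. We can then choose $\eps_j\downarrow0$ such that
\[
\sum_j\eps_j^{-n-1}\int_{B_{\eps_j}}\DD(h)\,dh<\infty .
\]
Let $F$ be the Borel set of flat pairs for this sequence. For any optimal plan $\pi$, Tonelli's theorem shows that $\sum_j\eps_j^{-n-1}\int_{B_{\eps_j}}D_h(x,y)\,dh$ is $\pi$-integrable. Hence $\pi(F)=1$. This part of the argument is also valid for $p=1$.

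By Theorem~\ref{th:rigid}, for each $x$ there is at most one $y$ with $(x,y)\in F$. Exchanging $(\mu,\phi)$ with $(\nu,\psi)$ shows that for each $y$ there is at most one such $x$. By the Lusin--Souslin theorem, $F$ is the graph of an injective Borel map $T$ defined on a Borel set. Every optimal plan is concentrated on this graph and has first marginal $\mu$, so it equals $(\mathrm{id},T)_\#\mu$. This proves (i).

Statement (ii) is Theorem~\ref{th:rigid} with $y_1=y_2=T(x)$.
\end{proof}

\subsection{Proof of the results on interpolation and on the distance cost}\label{app:ac}

We regularize random curves by small random translations. Fix a nonzero smooth function $\zeta$ with compact support in the open unit ball of $\g$. Let $g_\eps$ be a random element of $B_\eps$ with density $\kappa_\eps(\exp Z)=c_\eps\zeta(Z/\eps)^2$, where $c_\eps$ is a normalizing constant. For every $Z\in\g$, viewed as a left-invariant vector field, scaling gives
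\begin{equation}\label{eq:fisher}
\int_{\{\kappa_\eps>0\}}\frac{(Z\kappa_\eps)^2}{\kappa_\eps}\,dh\le\frac{C|Z|^2}{\eps^2}.
\end{equation}

Let $\gamma$ be a random horizontal curve, independent of $g_\eps$. Assume that it stays in a fixed compact set and that its control satisfies $|u_t|\le R$ for a constant $R$. We write $\sigma_t$ for the law of $\gamma(t)$, and we set
\[
Y_t=g_\eps\gamma(t),\qquad \bar u_t=\E[u_t\mid Y_t].
\]
The law of $Y_t$ and its density are both denoted by $\rho_t$.

\begin{lemma}\label{lem:entropy}
With this notation, the following statements hold.
\begin{enumerate}
\item[(a)] For every $p\ge1$, one has $W_p^p(\rho_0,\rho_1)\le\int_0^1\E|\bar u_t|^p\,dt$.
\item[(b)] If $\int_0^{t_0}\E|u_t-\bar u_t|^2\,dt=O(\eps^2)$ as $\eps\to0$, then $\Ent(\sigma_t)\le\Ent(\sigma_0)+C\sqrt t$ for $0\le t\le t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By right invariance of the Haar measure, $\rho_t(y)=\E\,\kappa_\eps(y\gamma(t)^{-1})$. Define $j_t(y)=\E[u_t\,\kappa_\eps(y\gamma(t)^{-1})]$. Put $v_t=j_t/\rho_t$ where $\rho_t>0$, and $v_t=0$ elsewhere. Then $\bar u_t=v_t(Y_t)$ and $|v_t|\le R$. The functions $\rho_t$ and $j_t$ are smooth and compactly supported in $y$, and $\rho_t$ is Lipschitz in $t$. Differentiating in $t$ gives the continuity equation
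\begin{equation}\label{eq:CE}
\partial_t\rho_t+\sum_{i=1}^rX_i\langle j_t,X_i\rangle=0 .
\end{equation}

\medskip\noindent(a) The superposition principle \cite[Theorem 8.2.1]{AGS08} states that a narrowly continuous probability solution of a continuity equation with bounded velocity is the family of marginals of a random integral curve of that velocity. We apply it after embedding $\G$ as a closed submanifold of a Euclidean space. It gives a random horizontal curve $\eta$ with marginals $\rho_t$ and control $v_t(\eta(t))$. The distance between its end points is at most its length, so $d^p(\eta(0),\eta(1))\le\int_0^1|v_t(\eta(t))|^p\,dt$. Taking expectations proves (a).

\medskip\noindent(b) For $\delta>0$, we multiply \eqref{eq:CE} by $1+\log(\rho_t+\delta)$ and integrate by parts. The resulting integrand $\langle j_t,\nabla_H\rho_t\rangle/(\rho_t+\delta)$ is bounded by $R|\nabla_H\rho_t|$. Letting $\delta\to0$ gives
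\begin{equation}\label{eq:dEnt}
\Ent(\rho_t)-\Ent(\rho_0)=\int_0^t\!\int\langle v_\tau,\nabla_H\rho_\tau\rangle\,dy\,d\tau .
\end{equation}

Let $S_\tau$ be the horizontal gradient of $y\mapsto\log\kappa_\eps(y\gamma(\tau)^{-1})$ at $y=Y_\tau$. Its $i$-th component is the derivative of $\log\kappa_\eps$ at $g_\eps$ along the left-invariant field $\Ad_{\gamma(\tau)}X_i$. Hence $\E[S_\tau\mid\gamma]=0$ and, by \eqref{eq:fisher}, $\E|S_\tau|^2\le C/\eps^2$. Moreover $\nabla_H\rho_\tau(y)=\rho_\tau(y)\,\E[S_\tau\mid Y_\tau=y]$. Since $u_\tau$ is a function of $\gamma$, we get
\[
\int\langle v_\tau,\nabla_H\rho_\tau\rangle\,dy
=\E\langle\bar u_\tau,S_\tau\rangle
=\E\langle\bar u_\tau-u_\tau,S_\tau\rangle
\le\frac C\eps\big(\E|u_\tau-\bar u_\tau|^2\big)^{1/2}.
\]
By \eqref{eq:dEnt} and the Cauchy--Schwarz inequality, $\Ent(\rho_t)\le\Ent(\rho_0)+C\sqrt t$ for $t\le t_0$, with $C$ independent of $\eps$.

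A left translation by $h$ multiplies the Haar measure by a constant $1+O(|h|)$. Convexity of the entropy therefore gives $\Ent(\rho_0)\le\Ent(\sigma_0)+O(\eps)$. Finally, $\rho_t$ converges weakly to $\sigma_t$ as $\eps\to0$, and the entropy is weakly lower semicontinuous on measures supported in a fixed compact set. This proves (b).
\end{proof}

The next lemma connects this regularization to the Bregman estimate.

\begin{lemma}\label{lem:jensen}
Let $p\ge1$ and suppose that $\DD(h)=O(|h|^2)$. Suppose also that the law of $(\gamma(0),\gamma(1))$ is bounded above by a constant multiple of an optimal plan, and that $\int_0^1|u_t|^p\,dt=d^p(\gamma(0),\gamma(1))$ almost surely. Then
\begin{equation}\label{eq:jensen}
\int_0^1\big(\E|u_t|^p-\E|\bar u_t|^p\big)\,dt=O(\eps^2),
\end{equation}
and the integrand is nonnegative.
\end{lemma}

\begin{proof}
Nonnegativity is Jensen's inequality. By Lemma~\ref{lem:entropy}(a) and \eqref{eq:dual},
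\[
\int_0^1\E|\bar u_t|^p\,dt\ge W_p^p(\rho_0,\rho_1)\ge\E\big[\phi(Y_0)+\psi(Y_1)\big].
\]
Thus the left-hand side of \eqref{eq:jensen} is at most
\[
\E\,D_{g_\eps}(\gamma(0),\gamma(1))\le C\,\E\,\DD(g_\eps)=O(\eps^2).\qedhere
\]
\end{proof}

By measurable selection, every optimal plan is the law of the end points of a random geodesic. Since the marginals have compact support, this geodesic stays in a compact set and has bounded length.

\begin{proof}[Proof of Theorem~\ref{th:interp}]
By Theorem~\ref{th:bregman}, we may assume that $\DD(h)=O(|h|^2)$. Let $\gamma$ be a random geodesic whose end points are distributed according to the optimal plan. By Theorem~\ref{th:main}, $\gamma(t)$ has law $\mu_t$.

If $p=2$, the integrand of \eqref{eq:jensen} is $\E|u_t-\bar u_t|^2$. The entropy bound then follows from Lemma~\ref{lem:entropy}(b).

We now prove absolute continuity for any $p>1$. Write $\mu=f\,dx$. For an integer $M\ge1$, condition $\gamma$ on the event
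\[
\mathcal E_M=\big\{f(\gamma(0))\le M,\ d(\gamma(0),\gamma(1))\ge1/M\big\},
\]
provided that it has positive probability. Lemma~\ref{lem:jensen} applies to the conditioned curve. We use the standard inequality
\[
|a|^p-|b|^p-p|b|^{p-2}\langle b,a-b\rangle\ge c_p(|a|+|b|)^{p-2}|a-b|^2
\]
with $a=u_t$ and $b=\bar u_t$. The linear term has expectation zero, and $1/M\le|a|+|b|\le2R$. Hence \eqref{eq:jensen} gives $\int_0^1\E|u_t-\bar u_t|^2\,dt=O(\eps^2)$.

The conditioned initial law has a bounded density, hence finite entropy. By Lemma~\ref{lem:entropy}(b), the conditioned law of $\gamma(t)$ is a.c.\ for every $t\in[0,1]$. Up to a null set, the events $\mathcal E_M$ exhaust the nonconstant geodesics. The constant geodesics contribute to $\mu_t$ a measure bounded by $\mu$. Therefore $\mu_t$ is a.c.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:L1}]
The set of optimal plans is weakly compact, so it contains a minimizer $\pi$ of $\int d^2(x,y)\,d\pi$. A coupling is optimal if and only if it is concentrated on the closed set
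\[
\Sigma=\{(x,y)\in K\times K:\phi(x)+\psi(y)=d(x,y)\}.
\]
Thus $\pi$ is optimal for the lower semicontinuous cost equal to $d^2$ on $\Sigma$ and to $+\infty$ elsewhere. An optimal plan of finite cost for such a function is concentrated on a cyclically monotone Borel set \cite[Theorem 6.1.4]{AGS08}. So there is $\Gamma\subset\Sigma$, with $\pi(\Gamma)=1$, such that
\begin{equation}\label{eq:monotone}
d^2(x,y)+d^2(x',y')\le d^2(x,y')+d^2(x',y)
\end{equation}
whenever $(x,y),(x',y')\in\Gamma$ and $(x,y'),(x',y)\in\Sigma$.

Let $\pi_x$ be the conditional law of $y$ given $x$. We claim that $d(x,\cdot)$ is $\pi_x$-a.s.\ constant for $\mu$-a.e.\ $x$. Suppose not. Then there are $0<a<b$ and a Borel set $A$, with $\mu(A)>0$, such that the density of $\mu$ is bounded on $A$ and, for $x\in A$,
\[
\pi_x\{y:(x,y)\in\Gamma,\ d(x,y)\le a\}>0,\qquad
\pi_x\{y:d(x,y)\ge b\}>0 .
\]

\medskip\noindent\emph{Step 1: some geodesics from $A$ meet $A$ again.}
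Take a random geodesic with end points distributed according to $\pi$. Condition it to start in $A$ and to have length $\ell\ge b$. Reparametrize it so that its speed is $b$ on $[0,1/2]$ and $2\ell-b$ on $[1/2,1]$. By Theorem~\ref{th:bregman}, Lemma~\ref{lem:jensen} applies with $p=1$. For a.e.\ $t\le1/2$, we have $|\bar u_t|\le|u_t|=b$, and so
\[
\E|u_t-\bar u_t|^2=\E\big(b^2-|\bar u_t|^2\big)\le2b\,\E\big(|u_t|-|\bar u_t|\big).
\]
Lemma~\ref{lem:entropy}(b) gives $\Ent(\sigma_t)\le\Ent(\sigma_0)+C\sqrt t$ for $t\le1/2$. Here $\Ent(\sigma_0)$ is finite and $\sigma_0(A)=1$.

If $\sigma_t(A)=0$, then $\sigma_t$ and $\sigma_0$ are mutually singular, and
\[
\Ent\Big(\frac{\sigma_0+\sigma_t}2\Big)
=\frac{\Ent(\sigma_0)+\Ent(\sigma_t)}2-\log2
\le\Ent(\sigma_0)+C\sqrt t-\log2 .
\]
Since $\sigma_t\to\sigma_0$ weakly as $t\to0$, lower semicontinuity rules this out for small $t$. We can therefore fix $t\in(0,1/2]$ such that $\sigma_t(A)>0$ and $\tau:=bt<b-a$.

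\medskip\noindent\emph{Step 2: exchanging the targets.}
By Step 1, there are $(x,y)\in\Gamma$ and $x'\in A$ such that
\[
d(x,y)=\ell\ge b,\qquad d(x,x')=\tau,\qquad d(x',y)=\ell-\tau .
\]
As $x'\in A$, there is $y'$ with $(x',y')\in\Gamma$ and $\ell':=d(x',y')\le a$. By \eqref{eq:dual} and the triangle inequality,
\[
\ell+\ell'=\phi(x)+\psi(y')+\phi(x')+\psi(y)\le d(x,y')+d(x',y)\le(\ell'+\tau)+(\ell-\tau).
\]
Equality holds throughout. Hence $(x,y')$ and $(x',y)$ belong to $\Sigma$, and $d(x,y')=\ell'+\tau$. But
\[
(\ell'+\tau)^2+(\ell-\tau)^2-\ell^2-\ell'^2=2\tau(\tau+\ell'-\ell)<0,
\]
which contradicts \eqref{eq:monotone}. This proves the claim.

\medskip\noindent\emph{Step 3: conclusion.}
As in the proof of Theorem~\ref{th:main}, $\pi$ is concentrated on the set of flat pairs. By the claim and Theorem~\ref{th:rigid}, $\pi_x$ is a Dirac mass for $\mu$-a.e.\ $x$. So every minimizer of the secondary problem is induced by a map. The average of two minimizers is again a minimizer, and it is induced by a map only if the two coincide.
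\end{proof}

\subsection{Proof of the result on barycenters}\label{app:bary}

\begin{proof}[Proof of Theorem~\ref{th:bary}]
Let $K_i=\supp\nu_i$. On $K_1\times\dots\times K_N$, consider the continuous cost
\[
c(x_1,\dots,x_N)=\min_{y\in\G}\sum_i\omega_id^2(x_i,y),
\]
and let $c_*$ be the minimum of its integral over the couplings of $\nu_1,\dots,\nu_N$. By multi-marginal duality for continuous costs on compact metric spaces \cite{Kel84,CE10}, there are $f_i\in C(K_i)$ such that
\[
\sum_i\omega_if_i(x_i)\le c(x_1,\dots,x_N),\qquad\sum_i\omega_i\int f_i\,d\nu_i=c_* .
\]
Define $\psi_i(y)=\min_{x\in K_i}\{d^2(x,y)-f_i(x)\}$ for $y\in\G$, and set $\Psi=\sum_i\omega_i\psi_i$. The function $\Psi$ is continuous and nonnegative, and it tends to $+\infty$ at infinity. For every $\mu$ with finite second moment,
\begin{equation}\label{eq:barylower}
W_2^2(\nu_i,\mu)\ge\int f_i\,d\nu_i+\int\psi_i\,d\mu,
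\qquad\text{hence}\qquad
J(\mu)\ge c_*+\int\Psi\,d\mu .
\end{equation}
Pushing an optimal coupling forward by a measurable choice of minimizer $y$ gives a measure with $J\le c_*$. So barycenters exist. Every barycenter $\bar\mu$ is supported in the compact set $\{\Psi=0\}$ and gives equality in all the inequalities \eqref{eq:barylower}.

Let $K$ be a compact set whose interior contains $\{\Psi=0\}$ and all the $K_i$. Put $\phi_i(x)=\min_{y\in K}\{d^2(x,y)-\psi_i(y)\}$. Then $\phi_i\ge f_i$ on $K_i$, so $(\phi_i,\psi_i)$ is an optimal pair for $(\nu_i,\bar\mu)$. Let $\DD_i\ge0$ be its divergence. Since $\Psi=0\le\Psi^h$ on the support of $\bar\mu$,
\[
\sum_i\omega_i\DD_i(h)
=\sum_i\omega_i\int(\phi_i-\phi_i^h)\,d\nu_i+\int(\Psi-\Psi^h)\,d\bar\mu
\le\sum_i\omega_i\int(\phi_i-\phi_i^h)\,d\nu_i .
\]
We add the same inequality for $h^{-1}$ and estimate the right-hand side by \eqref{eq:first-form} or \eqref{eq:second-form}. This gives $\DD_i(h)=o(|h|)$ under Assumption~\ref{hyp:1}, and $\DD_i(h)=O(|h|^2)$ under Assumption~\ref{hyp:2}.

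Theorem~\ref{th:main} therefore applies to $(\nu_i,\bar\mu)$, for every $i$ and every barycenter $\bar\mu$. Let $\bar\mu,\bar\mu'$ be two barycenters, with optimal plans $\pi,\pi'$ from $\nu_1$. By convexity, $(\bar\mu+\bar\mu')/2$ is a barycenter. The plan $(\pi+\pi')/2$ from $\nu_1$ to this measure is concentrated on $\{\phi_1(x)+\psi_1(y)=d^2(x,y)\}$, so it is optimal. It is thus induced by a map, which forces $\pi=\pi'$ and $\bar\mu=\bar\mu'$.

Under Assumption~\ref{hyp:2}, Theorem~\ref{th:interp} applies to $(\nu_1,\bar\mu)$. Taking $t=1$ shows that $\bar\mu$ is a.c.
\end{proof}

\end{document}
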